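\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\CN}{\mathbb{C}}
\newcommand{\RN}{\mathbb{R}}
\newcommand{\ZN}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\W}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ovl}{\overline}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{prop}[thr]{Proposition}
\newtheorem{cor}[thr]{Corollary}
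\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\numberwithin{equation}{section}

\title{Unitarizability of Harish-Chandra bimodules over quantized Higgs branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the hyperk\"ahler quotient of a quaternionic vector space by a connected compact group, and assume that its sphere partition function converges. We prove that for every real quantization parameter in the domain of convergence the sphere trace satisfies Hodge--Riemann relations, on the quantization of $X$ and on its translation bimodules. This gives nondegenerate short star-products on $X$, and principal and complementary series of unitarizable Harish-Chandra bimodules in arbitrary rank. In particular, every affine Nakajima quiver variety has an even unitary short star-product in the sense of Beem, Peelaers and Rastelli.
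\end{abstract}

\section{Introduction}

Let $\mc A,\mc A'$ be complex algebras and $\rho\colon\mc A\to\mc A'$ be an antilinear isomorphism. An $\mc A$-$\mc A'$-bimodule is {\it unitarizable} if it has a positive definite Hermitian form that is $\rho$-invariant: $(am,n)=(m,n\rho(a))$.

Two problems lead to this notion. For central reductions of enveloping algebras, unitarizable Harish-Chandra bimodules correspond to unitary representations of complex groups. For a filtered quantization of a hyperk\"ahler cone $X$, a positive form on the regular bimodule gives a star-product $a*b=\sum C_k(a,b)$ on $\CN[X]$ that is {\it short}: $C_k(a,b)=0$ for $k>\min(\deg a,\deg b)$. A short star-product is {\it nondegenerate} if the constant term of $a*b$ is a nondegenerate pairing, and {\it even} if $C_k(a,b)=(-1)^kC_k(b,a)$. It is {\it unitary} if it is preserved by the quaternionic structure $\rho$ and $a*\rho(a)$ has positive constant term for $a\ne0$. Beem, Peelaers and Rastelli~\cite{BPR} conjectured that Higgs and Coulomb branches of 3-dimensional superconformal theories have even unitary short star-products.

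Our setting is the following. Let $V$ be a faithful quaternionic representation of a connected compact group $K$, $G$ be the complexification of $K$, and $\mu\colon V\to\g^*$ be the moment map. The {\it Higgs branch} is the scheme $X=\mu^{-1}(0)/\!/G$. Quantum Hamiltonian reduction attaches an algebra $\mc A_\lambda$ to each character $\lambda$ of $\g$, and an $\mc A_\lambda$-$\mc A_{\lambda'}$-bimodule $M_{\lambda,\lambda'}$ to each pair such that $\lambda'-\lambda$ is a character of $G$. For $\xi\in\mf p=i\mf k$ put
\[\Delta(\xi)=\tfrac14\tr_V|\xi|-\tfrac12\tr_\g|\ad\xi|.\]
{\it Throughout we assume that $\Delta(\xi)>0$ for $\xi\neq0$}, that is, the theory is good or ugly in the sense of~\cite{GW}. We call $\lambda$ real if it is real on $\mf p$, and define the open polytope
\[\Pi=\{\lambda\text{ real}\ :\ |\lambda(\xi)|<\Delta(\xi)\text{ for all nonzero }\xi\in\mf p\}.\]
For $\Re\lambda\in\Pi$ the algebra $\mc A_\lambda$ has a twisted trace $T_\lambda$ given by a convergent integral over $G$, the {\it sphere trace}~\cite{DPY,G,GHRWZ}.

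Positive traces are classified for Kleinian singularities of type $A$ in~\cite{EKRS}, for type $D$ in~\cite{KV}, and for abelian gauge theories in~\cite{K2}. Klyuev~\cite{K1} classified positive forms on bimodules in type $A$ for generic parameters; that paper is our starting point. All these works use a Coulomb branch presentation, which turns positivity into positivity of a weight function. A general Higgs branch has no such presentation. Etingof and Stryker~\cite{ES} constructed nondegenerate short star-products on quotient singularities and nilpotent cones, and named quiver varieties as the next case. The closest work on nonabelian Higgs branches is by Gaiotto~\cite{G}. He gave an argument for positivity of $T_\lambda$ at imaginary $\lambda$, based on averaging over $G$ (compare~\cite{Li}). He also predicted positivity for the bimodules $M_{\lambda,-\ovl\lambda}$, and for $T_\lambda$ in the domain of convergence when the reality condition on $\lambda$ is twisted by a Weyl group element.

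Our main result concerns real parameters, where $\mc A_\lambda$ usually has no conjugation quantizing $\rho$. It always has an antilinear {\it anti}automorphism $a\mapsto a^\dagger$. Theorem~\ref{ThrHR} says that if $\frac12(\lambda+\lambda')\in\Pi$ and a nonzero $a\in M_{\lambda,\lambda'}$ of degree $d$ is orthogonal to all elements of smaller degree, then
\[i^{-d}\,T_\lambda(aa^\dagger)>0.\]
We do not assume that $\mu$ is flat or that $V$ is of cotangent type. This has the following consequences.
\begin{enumerate}
\item For every $\lambda\in\Pi$, and for Weil generic complex $\lambda$, the algebra $\mc A_\lambda$ is given by a nondegenerate short star-product on $\CN[X]$. For $\lambda=0$ it is even and unitary (Corollaries~\ref{CorStar} and~\ref{CorBPR}).
\item Every affine quiver variety, for any quiver and dimension vector, has an even unitary short star-product (Theorem~\ref{ThrQuiverBPR}).
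\item Let $w$ be the identity or, more generally, a duality of the theory (Definition~\ref{DefDuality}). If $\lambda'=-w\ovl\lambda$ and $\frac12\Re(\lambda+\lambda')\in\Pi$, then $T_\lambda$ gives an invariant positive semidefinite form on $M_{\lambda,\lambda'}$. It is definite if $\lambda$ is real, or if $\mu^{-1}(0)$ is reduced and its generic orbit is closed and free (Theorem~\ref{ThrUnitary}). For quiver varieties we construct dualities from the Weyl group (Theorem~\ref{ThrQuiver}).
\end{enumerate}
The case $w=1$, $\lambda=\lambda'$ of the last statement is the one discussed by Gaiotto. The cases $w\neq1$ are complementary series, and they include Kleinian singularities of type $E$. We construct one distinguished form on each bimodule and do not classify all positive forms. Apart from quiver varieties, we do not treat theories in which $\Delta$ fails to be positive.

The passage through $\dagger$ is modelled on the $c$-invariant forms of~\cite{ALTV}. The idea that such a form should polarize an infinite-dimensional Hodge structure, so that unitarity can be read off from the associated graded, is due to Schmid and Vilonen~\cite{SV}; see also~\cite{DV}. We do not use Hodge modules. We observe that the Weyl algebra of $V$ is a polarized variation of Hodge structure of infinite rank over the complex manifold $G$, and represent elements of $M_{\lambda,\lambda'}$ by harmonic forms.

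Section~\ref{SecTraces} defines the sphere trace. Section~\ref{SecHR} proves the Hodge--Riemann relations, and Section~\ref{SecUnitary} deduces unitarizability. Section~\ref{SecQuiver} deals with quiver varieties and ends with Kleinian singularities, where we compare the answer with~\cite{K1} and with the unitary dual of $\SL(2,\CN)$.

\section{Sphere traces}\label{SecTraces}
\subsection{Twisted traces on the Weyl algebra}

Let $\W$ be the Weyl algebra of $V$, so that the symplectic form is the commutator $[u,v]$. It is filtered with $V$ in degree one. We identify $\gr\W$ with $\CN[V]$ by sending $u$ to $[u,\cdot]$. The quaternionic structure is an antilinear map $\rho\colon V\to V$ such that $\rho^2=-1$, $[\rho u,\rho v]=\ovl{[u,v]}$ and $\langle u,v\rangle=[u,\rho v]$ is positive definite. The adjoint of $g\in\Sp(V)$ satisfies $g^*\rho=\rho g^{-1}$.

Extend $\rho$ to an antilinear automorphism of $\W$. Let $s=\rho^2$ be the parity, $\sigma$ be the antiautomorphism with $\sigma(u)=iu$, and $a^\dagger=\sigma(\rho(a))$. Then $a^{\dagger\dagger}=s(a)$. For $\xi\in\mf{sp}(V)$ let $\hat\xi\in\W$ be the symmetrized quadratic element with $[\hat\xi,u]=\xi u$. We have $\sigma(\hat\xi)=-\hat\xi$ and $\hat\xi^\dagger=\widehat{\xi^*}$.

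A functional $T$ is a {\it $g$-twisted trace} if $T(ab)=T(bg(a))$. For $p\in\Sp(V)$ without negative eigenvalues put $B_p(u,v)=[p(1+p)^{-1}u,v]$. Define a functional $\tau_p$ on $\W$ and the Wick ordering $SV\to\W$ by the generating series
\[\tau_p(e^u)=\det(1+p)^{-1/2}e^{B_p(u,u)/2},\qquad \wick{e^u}_p=e^{u-B_p(u,u)/2}.\]
Both are holomorphic in $p$. Since $B_p(u,v)-B_p(v,u)=[u,v]$, we have
\begin{equation}\label{EqWick}
\tau_p(\wick{e^u}_p\,e^v)=e^{B_p(u,v)}\tau_p(e^v).
\end{equation}

\begin{lem}\label{LemTau}
\begin{enumerate}
\item $\tau_p$ is an $sp$-twisted trace, and such a trace is determined by its value at $1$.
\item $\frac{d}{dt}\big|_{t=0}\tau_{pe^{t\xi}}(a)=\tau_p(\hat\xi a)$.
\item $\tau_{p^{-1}}\circ\sigma=\tau_p$. If $p$ is positive Hermitian, then $\tau_p(a^\dagger)=\ovl{\tau_p(a)}$.
\end{enumerate}
\end{lem}
\begin{proof}
The trace property follows from~\eqref{EqWick} and $B_p(v,-pu)=B_p(u,v)$. An $sp$-twisted trace kills $ua+a\,p(u)$, which has the same symbol as $(1+p)(u)\,a$. This gives uniqueness by induction on the degree, and uniqueness gives (3).

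Denote either side of (2) by $\phi(a)$. In both cases $\phi(ab)-\phi(b\,sp(a))=\tau_p([\hat\xi,a]b)$, so their difference is an $sp$-twisted trace. At $a=1$ both sides equal $-\frac12\tr(\xi p(1+p)^{-1})\tau_p(1)$, as one checks on $\hat\xi=u^2/2$.
\end{proof}

Now let $p=e^\xi$ with $\xi\in\mf{sp}(V)$ Hermitian, and let $\W_k(p)$ be the image of $S^kV$ under Wick ordering. By~\eqref{EqWick} these spaces are orthogonal for the form $\tau_p(ab^\dagger)$. We have $B_p(u,v^\dagger)=i\langle p(1+p)^{-1}u,v\rangle$, so $i^{-k}\tau_p(ab^\dagger)$ is positive definite on $\W_k(p)$. Let $|\cdot|_p$ be the norm on $\W$ given by the orthogonal sum of these positive forms. Then $|\tau_p(ab^\dagger)|\le|a|_p|b|_p$. Eigenspaces of $\xi$ in $\W$ are orthogonal both for the form and for the norm. Put $\ell(\xi)=\frac14\tr_V|\xi|$, so that $\tau_p(1)$ is comparable to $e^{-\ell(\xi)}$.

\begin{lem}\label{LemMonotone}
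For each $d$ there is a constant $C$ such that for all Hermitian $\xi$, all $t\in[0,1]$ and all $a\in\W_{\le d}$ with $[\hat\xi,a]=ca$ we have
\[|a|^2_{e^\xi}\le C\,e^{(1-t)(c/2-\ell(\xi))}\,|a|^2_{e^{t\xi}}.\]
\end{lem}
\begin{proof}
Let $N_\xi$ be the Hilbert norm obtained by multiplying $|\cdot|_{e^\xi}$ by $e^{\ell(\xi)/2-c/4}$ on the $c$-eigenspace of $\xi$, for each $c$. We need $N_\xi\le CN_{t\xi}$ on $\W_{\le d}$. Diagonalize $\xi$ in an orthonormal basis $x_k$, $y_k=\rho x_k$. Both norms are tensor products over $k$, so we can assume that $V$ has basis $x,y$ with $\xi x=rx$, $\xi y=-ry$. The Wick monomials are orthogonal and
\[\big|\wick{x^jy^k}_{e^\xi}\big|^2_{e^\xi}=j!\,k!\,e^{(j-k)r/2}\,(2\cosh\tfrac r2)^{-j-k-1}.\]
So $N_\xi(\wick{x^jy^k}_{e^\xi})$ is comparable to $e^{-(j+k)|r|/4}$. The two orderings are related by
\[\wick{x^jy^k}_{e^{t\xi}}=\sum_l l!\binom jl\binom kl\varepsilon^l\,\wick{x^{j-l}y^{k-l}}_{e^\xi},\qquad\varepsilon=\frac{e^r}{1+e^r}-\frac{e^{tr}}{1+e^{tr}}.\]
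Since $|\varepsilon|\le e^{-t|r|}$, each term has $N_\xi$-norm at most $Ce^{-(j+k)t|r|/4}$. This is comparable to the $N_{t\xi}$-norm of the left-hand side.
\end{proof}

\subsection{Quantizations and bimodules via Hamiltonian reduction}

Let $\z$ be the center of $\g$. We regard $\lambda\in\z^*$ as a character of $\g$ and put $\g_\lambda=\{\hat\xi+\lambda(\xi):\xi\in\g\}$. For a character $\chi$ of $G$, a subscript $\chi$ denotes semi-invariants of weight $\chi$. Define
\[\mc A_\lambda=(\W/\g_\lambda\W)^G,\qquad M_{\lambda,\lambda'}=(\W/\g_\lambda\W)_\chi,\qquad\lambda'=\lambda+\chi,\]
with the quotient filtrations. For $a\in\W_\chi$ we have $\g_\lambda a=a\g_{\lambda'}$, so $M_{\lambda,\lambda'}$ is an $\mc A_\lambda$-$\mc A_{\lambda'}$-bimodule. Its associated graded is a quotient of the finitely generated $\CN[X]$-module $\CN[\mu^{-1}(0)]_\chi$, so it is Harish-Chandra. Since $(\g_\lambda\W)^G=(\W\g_\lambda)^G$, the map $\dagger$ descends to $\mc A_\lambda$ for real $\lambda$. We will also use the algebra
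\[\mc M=(\W/[\g,\g]\W)^{[G,G]}=\bigoplus_\chi\mc M_\chi.\]
The maps $\rho$ and $\sigma$ descend to $\mc M$, and $M_{\lambda,\lambda'}$ is the fiber at $-\lambda$ of the left $S\z$-module $\mc M_\chi$.

For $g\in G$ we always write $p=g^*g=e^\xi$ with $\xi\in\mf p$, and $p^\lambda=e^{\lambda(\xi)}$. The {\it sphere trace} is the integral with respect to Haar measure
\[T_\lambda(a)=\int_G p^\lambda\,\tau_p(a)\,dg.\]
It is $K$-invariant, and $T_{-\lambda}\circ\sigma=T_\lambda$ by Lemma~\ref{LemTau}.

\begin{lem}\label{LemConvergence}
Suppose that $\nu=\Re\lambda+\chi/2$ belongs to $\Pi$. If $a\in\W_\chi$ or $c\in\W_{-\chi}$, then $T_\lambda(ac)$ converges absolutely and is holomorphic in $\lambda$. It defines a pairing between $M_{\lambda,\lambda'}$ and $M_{\lambda',\lambda}$, and $T_\lambda(bac)=T_\lambda(ac\,s(b))$ for $b\in\mc A_\lambda$.
\end{lem}
\begin{proof}
For fixed $x\in\W$ the ratio $\tau_p(x)/\tau_p(1)$ is a polynomial in $p(1+p)^{-1}$, hence bounded. Under either assumption the trace property expresses $\tau_p(ac)$ as $e^{\chi(\xi)}\tau_p(x)$ for a fixed $x$. Therefore
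\begin{equation}\label{EqBound}
|\tau_p(ac)|\le C\min(1,e^{\chi(\xi)})\,e^{-\ell(\xi)}\le Ce^{\chi(\xi)/2-\ell(\xi)}.
\end{equation}
In coordinates $g=ke^{\xi/2}$ we have $dg=J(\xi)\,dk\,d\xi$, where $J(\xi)=\det_\g\frac{\sinh(\ad\xi/2)}{\ad\xi/2}\le e^{\frac12\tr|\ad\xi|}$. So the integrand is $O(e^{\nu(\xi)-\Delta(\xi)})$, and this decays exponentially.

By Lemma~\ref{LemTau}, the derivative of $p^\lambda\tau_p(ac)$ along the holomorphic left-invariant vector field $\eta\in\g$ is $p^\lambda\tau_p((\hat\eta+\lambda(\eta))ac)$. Both functions are integrable. Using cutoffs with bounded left-invariant derivatives we get $T_\lambda(\g_\lambda ac)=0$. Together with $a\g_{\lambda'}=\g_\lambda a$ for $a\in\W_\chi$, this shows that the pairing descends. The last claim holds because $p(b)=b$ for $b\in\W^G$.
\end{proof}

\section{Hodge--Riemann relations in the case of real parameter}\label{SecHR}

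In this section $\lambda$ is real, $\nu=\lambda+\chi/2\in\Pi$ and $m=\dim_\CN G$. Elements of opposite parity are orthogonal for all our forms, so we fix $\epsilon\in\{0,1\}$ and work with the part $\W^\epsilon$ of parity $\epsilon$.

\subsection{A variation of Hodge structure on $G$}

Let $\theta=g^{-1}dg$, and let $\Theta$ be an invariant holomorphic volume form such that $i^{m^2}\Theta\wedge\ovl\Theta$ is our Haar measure. Put $f(x)=x/(1-e^{-x})$. We have
\begin{equation}\label{EqMC}
\theta+\Ad(p^{-1})\theta^*=p^{-1}dp=f(\ad\xi)^{-1}d\xi.
\end{equation}
It follows that $\ovl\partial(\frac12\tr\xi^2)=\tr(\xi\theta^*)$ and
\[\omega:=i\partial\ovl\partial(\tfrac12\tr\xi^2)=i\tr\big(f(\ad\xi)\theta\wedge\theta^*\big).\]
Since $f>0$, this is a $K\times K$-invariant K\"ahler form, the standard one on $G\cong T^*K$. It is complete, because $\|\xi\|=(\tr\xi^2)^{1/2}$ is proper and has bounded gradient. Its volume form is a multiple of $dk\,d\xi$, because $\det f(\ad\xi)=J(\xi)^{-1}$.

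Let $E$ be the trivial bundle over $G$ with fiber $\W^\epsilon$. All forms we consider take values in some $\W_{\le k}$. Put
\[\nabla=d+(\hat\theta+\lambda(\theta))\wedge,\qquad S_g(a,b)=p^\lambda\tau_p(ab^\dagger),\]
where $\hat\theta$ acts by left multiplication. The connection $\nabla$ is flat and raises the degree in $\W$ by at most $2$. By Lemma~\ref{LemTau} the form $i^{-\epsilon}S$ is Hermitian and $\nabla$-parallel. The smooth subbundles $E_k=\W_k(p)$ have finite rank and are orthogonal, and $i^{-k}S$ is positive on $E_k$. So $E$ is a polarized complex variation of Hodge structure, except that it has infinitely many Hodge bundles. Its Hodge norm is $p^{\lambda/2}|\cdot|_p$.

We say that a form of type $(r,r')$ with values in $E_k$ has {\it level} $k+2(m-r)$. Forms of a given level are sections of a bundle of finite rank. Since $S$ is parallel, we have
\[\nabla=\partial_E+\ovl\partial_E+\vartheta+\vartheta^*.\]
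Here $\partial_E+\ovl\partial_E$ is a unitary connection on each $E_k$, $\vartheta\colon E_k\to E_{k+2}$ has type $(1,0)$, and $\vartheta^*$ is its adjoint, of type $(0,1)$. The operator $D''=\ovl\partial_E+\vartheta$ preserves the level and $D'=\partial_E+\vartheta^*$ lowers it by $2$. So flatness gives $D'^2=D''^2=D'D''+D''D'=0$.

We have Deligne's K\"ahler identities $[\Lambda,D'']=-iD'^*$, $[\Lambda,D']=iD''^*$, see~\cite[\S2]{Z}. They are local and are checked separately for the unitary connection and for $\vartheta$, so the infinite rank plays no role. It follows that
\[\Box:=\nabla\nabla^*+\nabla^*\nabla=2(D''D''^*+D''^*D'')\]
preserves the level and commutes with multiplication by $\omega$. We call $L^2$ forms killed by $\Box$ {\it harmonic}. They are smooth by ellipticity. Since $\omega$ is complete, the usual cutoff argument shows that they are killed by $\nabla$ and $\nabla^*$.

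For $L^2$ forms of degree $m$ put
\[Q(\beta,\beta')=i^{m^2}\int_G S(\beta\wedge\ovl{\beta'}).\]
This pairing is continuous, and different levels are orthogonal. A scalar form $\beta$ of type $(m-r',r')$ with $\omega\wedge\beta=0$ satisfies $i^{m^2}\beta\wedge\ovl\beta=(-1)^{r'}|\beta|^2\,\mathrm{vol}$. Hence
\begin{equation}\label{EqSign}
Q(\beta,\beta)=i^j\|\beta\|^2\qquad\text{if $\beta$ has level $j$ and $\omega\wedge\beta=0$.}
\end{equation}

\subsection{Harmonic forms}

Let $a\in\W_\chi\cap\W^\epsilon$ have degree at most $d$, where $d\equiv\epsilon\pmod2$. The form $a\Theta$ is closed and has levels $\le d$. It is $L^2$: by Lemma~\ref{LemMonotone} with $t=0$, its squared norm is at most $C\int e^{\nu(\xi)-\Delta(\xi)}d\xi$. We have $Q(a\Theta,a\Theta)=T_\lambda(aa^\dagger)$.

Let $\mc E$ be the $L^2$ closure of the forms $\nabla\psi$, where $\psi$ is a smooth compactly supported $(m-1)$-form with levels $\le d$. Let $\beta$ be the component of $a\Theta$ orthogonal to $\mc E$. Write $\beta=\sum_{j\le d}\beta_j$ according to the level.

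\begin{lem}\label{LemHarmonic}
Each $\beta_j$ is harmonic and satisfies $\omega\wedge\beta_j=0$.
\end{lem}
\begin{proof}
In the sense of distributions, $\nabla\beta=0$ and $\nabla^*\beta$ has no components of level $\le d$. So $\nabla^*\beta$ has level $d+2$, and $\Box\beta=\nabla\nabla^*\beta$ has no components of level $<d$. Hence $\beta_j$ is harmonic for $j<d$. It follows that $\nabla\beta_d=0$ and that $\nabla^*\beta_d$ has level $d+2$. Taking components of level $d$ we get $D''\beta_d=D''^*\beta_d=0$, so $\beta_d$ is harmonic too.

We have $\omega\wedge a\Theta=0$ by type. So the harmonic form $\omega\wedge\beta$ is an $L^2$ limit of forms $\nabla(\omega\wedge\psi)$. It is orthogonal to them, hence zero. Its components by level are the forms $\omega\wedge\beta_j$.
\end{proof}

We need to go back from forms to elements of $\W$. Let $P=\exp\mf p$ and $\pi\colon G\to P$, $\pi(g)=g^*g$. The fibers of $\pi$ are the totally real submanifolds $Kg$. Hence a form $\varphi$ that is invariant under left translations by $K$ can be written uniquely as
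\begin{equation}\label{EqExpansion}
\varphi=\sum_I\pi^*\phi_I\wedge\theta^I.
\end{equation}
Here $\theta^I$ are exterior monomials in the components of $\theta$, the top one being $\Theta$, and $\phi_I$ are $\W$-valued forms on $P$. If $\varphi$ has levels $\le j$, then $\phi_I$ takes values in $\W_{\le j-2(m-|I|)}$. For $\varphi$ of degree $m$ the coefficient of $\Theta$ is a function on $P$. We denote its value at $1$ by $\mathrm{res}(\varphi)\in\W$.

The next proposition is the key step.

\begin{prop}\label{PropPairing}
Let $\varphi$ be a smooth closed left $K$-invariant $L^2$ form of degree $m$, and $a\in\W_\chi\cap\W^\epsilon$. Then $Q(\varphi,a\Theta)=T_\lambda(\mathrm{res}(\varphi)\,a^\dagger)$.
\end{prop}
\begin{proof}
Using~\eqref{EqExpansion}, define a scalar $m$-form on $P\times P=\{(q,p)\}$ by
\[\Omega=\sum_I p^\lambda\tau_p\big(\phi_I(q)\,a^\dagger\big)\wedge(p^{-1}dp)^I.\]
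By Lemma~\ref{LemTau}(2) and the Maurer--Cartan equation, the map $\varphi\mapsto\Omega$ intertwines $\nabla$ with $d$. So $\Omega$ is closed.

By~\eqref{EqMC}, $\pi^*(p^{-1}dp)$ equals $\theta$ modulo forms of type $(0,1)$, and these are killed by multiplication by $\ovl\Theta$. The integral of $\ovl\Theta$ over $Kg$ does not depend on $g$. Hence there is a constant $c$, depending only on $\Theta$, with $Q(\varphi,a\Theta)=c\int_{\{q=p\}}\Omega$. The same formula for the form $\mathrm{res}(\varphi)\Theta$ gives $T_\lambda(\mathrm{res}(\varphi)a^\dagger)=c\int_{\{q=1\}}\Omega$. Both integrals converge absolutely.

The two cycles are joined by the homotopy $H(t,\xi)=(e^{t\xi},e^\xi)$, $t\in[0,1]$, $\xi\in\mf p$. We claim that in the Euclidean metric on $[0,1]\times\mf p$
\begin{equation}\label{EqKey}
|H^*\Omega|\le C(1+\|\xi\|)^C\,e^{(1-t/2)(\nu(\xi)-\Delta(\xi))}\,|\varphi|(e^{t\xi/2}).
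\end{equation}

Choose an orthonormal basis of $\g$ consisting of eigenvectors of $\ad\xi$, with eigenvalues $x_k$, and put $x_k^-=\max(-x_k,0)$. At the point $e^{t\xi/2}\in G$ the components $\theta_k,\theta^*_k$ of $\theta,\theta^*$ in this basis are orthogonal. Up to a constant, $f(tx_k)^{1/2}\theta_k$ and $f(-tx_k)^{1/2}\theta_k^*$ are unit covectors. Expand $\varphi$ in monomials in these covectors. By~\eqref{EqMC}, $H^*\Omega$ is obtained by replacing each coefficient $v\in\W$ with $p^\lambda\tau_p(va^\dagger)$ and substituting
\[\theta\mapsto p^{-1}dp,\qquad\theta^*\mapsto\Ad(q)(q^{-1}dq-p^{-1}dp).\]
For $x_k\ne0$ this reads
\[\theta_k\mapsto\frac{1-e^{-x_k}}{x_k}\,d\xi_k,\qquad\theta_k^*\mapsto\frac{e^{-(1-t)x_k}-1}{x_k}\,d\xi_k.\]
For $x_k=0$ the images are $d\xi_k$ and $d(t\xi_k)-d\xi_k$. We have $f(x)\le(1+|x|)\min(1,e^x)$. So for $x_k\neq0$ both unit covectors go to multiples of $d\xi_k$ with coefficient at most $(1+|x_k|)^{1/2}e^{(1-t/2)x_k^-}$. Each $d\xi_k$ occurs at most once in a nonzero product. Hence, up to a polynomial factor, the image of any monomial is bounded by
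\[e^{(1-t/2)\sum x_k^-}=e^{(1-t/2)\frac12\tr|\ad\xi|}.\]

Only the $\chi(\xi)$-eigencomponent of $v$ pairs with $a$. Apply Lemma~\ref{LemMonotone} to this component, and to $a$ with $t=0$. We get
\[|p^\lambda\tau_p(va^\dagger)|\le C\,e^{(1-t/2)(\nu(\xi)-\ell(\xi))}\cdot q^{\lambda/2}|v|_q.\]
The last factor is the Hodge norm of $v$ at $e^{t\xi/2}$. Multiplying the two bounds gives~\eqref{EqKey}.

Let $\psi_R(\xi)$ be a cutoff with uniformly bounded gradient, equal to $1$ for $\|\xi\|\le R$ and to $0$ for $\|\xi\|\ge R+1$. By Stokes' theorem, the integrals of $\psi_RH^*\Omega$ over $t=0$ and $t=1$ differ by $\pm\int d\psi_R\wedge H^*\Omega$. Since $\nu\in\Pi$, by~\eqref{EqKey} this is at most
\[Ce^{-\varepsilon R}\int_0^1\!\int_{\|\xi\|\le R+1}|\varphi|(e^{t\xi/2})\,d\xi\,dt\]
for some $\varepsilon>0$. For $t\le(R+1)^{-1}$ the integrand is bounded, since $\varphi$ is smooth. For the other $t$, the Cauchy--Schwarz inequality bounds the inner integral by $C((R+1)/t)^{m/2}\|\varphi\|$. So the double integral grows polynomially in $R$, and the difference tends to zero.
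\end{proof}

\subsection{The signs of the sphere form}

\begin{thr}\label{ThrHR}
Let $\lambda$ be real, $\lambda'=\lambda+\chi$, $\frac12(\lambda+\lambda')\in\Pi$ and $M=M_{\lambda,\lambda'}$. Then $\gr M=\CN[\mu^{-1}(0)]_\chi$. If $a\in M_{\le d}$ is nonzero and $T_\lambda(ba^\dagger)=0$ for all $b\in M_{\le d-1}$, then
\[i^{-d}\,T_\lambda(aa^\dagger)>0.\]
In particular, the form $T_\lambda(ba^\dagger)$ is nondegenerate on every $M_{\le d}$.
\end{thr}
\begin{proof}
Let $a\in\W_\chi$ have degree at most $d$ and the parity of $d$. Suppose that $T_\lambda(ba^\dagger)=0$ for all $b\in\W_\chi$ of degree less than $d$. Consider the forms $\beta_j$ of Lemma~\ref{LemHarmonic}. The group $K\times K$ acts on $E$ by $(g,v)\mapsto(k_1gk_2^{-1},k_2(v))$ and preserves all the structures. So $\beta_j$ is left $K$-invariant and $\mathrm{res}(\beta_j)\in\W_\chi\cap\W_{\le j}$.

Closed $L^2$ forms are $Q$-orthogonal to $\mc E$. Hence for $j<d$ Proposition~\ref{PropPairing} and~\eqref{EqSign} give
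\[0=T_\lambda(\mathrm{res}(\beta_j)a^\dagger)=Q(\beta_j,a\Theta)=Q(\beta_j,\beta)=i^j\|\beta_j\|^2.\]
Therefore $\beta=\beta_d$ and
\[T_\lambda(aa^\dagger)=Q(a\Theta,a\Theta)=Q(\beta,\beta)=i^d\|\beta_d\|^2.\]

Suppose that this number is zero. Then $a\Theta$ is an $L^2$ limit of forms $\nabla\psi$ with $\psi$ of levels $\le d$. By averaging we can take $\psi$ left $K$-invariant. Since $\g$ is unimodular, $d\theta^I=0$ for $|I|=m-1$. So the coefficient of $\Theta$ in the expansion~\eqref{EqExpansion} of $\nabla\psi$ takes values in the finite-dimensional space $\g_\lambda\W_{\le d-2}$. Passing to the limit we get $a\in\g_\lambda\W_{\le d-2}$, so $a$ is zero in $M$.

This proves the inequality when $a$ has the parity of $d$. In general, the part of $a$ of the other parity lies in $M_{\le d-1}$ and is orthogonal to $M_{\le d-1}$. It vanishes by the same statement for $d-1$.

Finally, by Lemma~\ref{LemConvergence} the argument above applies to any $a\in\W_\chi\cap\g_\lambda\W$ of degree $d$ and pure parity. It gives $a\in\g_\lambda\W_{\le d-2}$, so the symbol of $a$ lies in the ideal generated by $\mu$. This computes $\gr M$.
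\end{proof}

We recall a result of Kontsevich~\cite[Proposition 3.3]{ES}. Let $T$ be an $s$-twisted trace on a filtered quantization $\mc A$ such that $T(ab)$ is nondegenerate on each $\mc A_{\le d}$. Put $\mc A^{(d)}=\mc A_{\le d}\cap\mc A_{\le d-1}^\perp$. Then the isomorphism $\gr\mc A\cong\bigoplus\mc A^{(d)}=\mc A$ defines a nondegenerate short star-product.

\begin{cor}\label{CorStar}
\begin{enumerate}
\item Each $\mc M_\chi$ is a free $S\z$-module, and $\gr M_{\lambda,\lambda+\chi}=\CN[\mu^{-1}(0)]_\chi$ for all complex $\lambda$.
\item For every $\lambda\in\Pi$ the sphere trace defines a nondegenerate short star-product on $\CN[X]$.
\item For $\lambda\in\z^*$ outside a countable union of algebraic hypersurfaces, $\mc A_\lambda$ is given by a nondegenerate short star-product.
\end{enumerate}
\end{cor}
\begin{proof}
Lifts of a homogeneous basis of $\CN[\mu^{-1}(0)]_\chi$ span $\mc M_\chi$ over $S\z$. They are independent in $M_{\lambda,\lambda+\chi}$ for $\lambda$ in the Zariski dense set $\Pi-\chi/2$, so they form a basis. This gives (1). Part (2) is the case $\chi=0$ of the theorem.

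Let $k\subset\CN$ be a countable field over which $G\subset\Sp(V)$ is defined. The points of $\z^*$ that lie on no hypersurface defined over $k$ form one orbit of $\operatorname{Aut}(\CN/k)$, and this orbit meets $\Pi$. Transporting the star-product by field automorphisms gives (3).
\end{proof}

\section{Unitarizability}\label{SecUnitary}
\subsection{Conjugations and dualities}

\begin{lem}\label{LemEven}
Let $\nu\in\Pi$. Suppose that $\mc A_\nu$ has a filtered antiautomorphism $\sigma'$ that preserves $T_\nu$ and acts on the degree $d$ part of $\CN[X]$ by $i^d$. Then the antilinear automorphism $\rho'(a)=\sigma'^{-1}(a^\dagger)$ satisfies $\rho'^2=s$ and $T_\nu(a\rho'(a))>0$ for $a\ne0$. The star-product defined by $T_\nu$ is even and unitary.
\end{lem}
\begin{proof}
Since $T_\nu$ is $s$-twisted, the left and right orthogonal complements of each filtered piece coincide. The map $\sigma'$ preserves $T_\nu$ and $\dagger$ conjugates it, so both preserve the spaces $\mc A_\nu^{(d)}$. Hence $\sigma'=i^d$ on $\mc A_\nu^{(d)}$, which means that the star-product is even. On this space $\rho'(a)=i^{-d}a^\dagger$, so $\rho'^2=s$ and $\gr\rho'=\rho$. Positivity follows from Theorem~\ref{ThrHR}.
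\end{proof}

Taking $\nu=0$ and $\sigma'=\sigma$ we get the following.

\begin{cor}\label{CorBPR}
The trace $T_0$ defines an even unitary short star-product on $\CN[X]$.
\end{cor}

For other parameters we need symmetries that identify different quantizations. Let $w$ be an involution of the character lattice of $G$, and $\z=\z^+\oplus\z^-$ be the decomposition into its eigenspaces. Put $\mc M^w=\bigoplus_{w\chi=\chi}\mc M_\chi$.

\begin{defn}\label{DefDuality}
We say that $w$ is a {\it duality} if it is equipped with a filtered automorphism $\gamma$ of $\mc M^w$ that preserves each $\mc M_\chi$ and satisfies the following:
\begin{enumerate}
\item $\gamma$ acts on $\z^\pm\subset\mc M_0$ by $\pm1$.
\item $\gr\gamma$ is the identity modulo the ideal generated by $\z^-$.
\item $T_{w\lambda}\circ\gamma=T_\lambda$ on $\mc M_0$ for all small real $\lambda$.
\end{enumerate}
\end{defn}

The identity, with $\gamma=1$, is always a duality. By analytic continuation, (3) holds whenever $\Re\lambda\in\Pi\cap w\Pi$. The antilinear automorphism $\rho_w=\gamma^{-1}\rho$ of $\mc M^w$ induces antilinear isomorphisms $\mc A_\lambda\to\mc A_{-w\ovl\lambda}$.

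\subsection{The kernel of the form}

For complex parameters we will first get a semidefinite form, so we need to control its kernel. We say that the reduction is {\it stable} if $\mu^{-1}(0)$ is reduced and the union of closed free $G$-orbits is dense in it.

\begin{prop}\label{PropKernel}
Suppose that the reduction is stable and $\Re\lambda+\chi/2\in\Pi$. If $a\in M_{\lambda,\lambda'}$ satisfies $T_\lambda(ac)=0$ for all $c\in M_{\lambda',\lambda}$, then $a=0$.
\end{prop}
\begin{proof}
Suppose that $a\ne0$, and represent it by $a\in\W_\chi$ of the smallest possible degree $d$. Its symbol $\bar a$ is not in the ideal generated by $\mu$. So $\bar a(z)\ne0$ at some $z\in\mu^{-1}(0)$ with closed free orbit. Take $z$ of minimal norm in this orbit. Then for each $\eta\in\g$ the symmetric form $[\eta\,\cdot,\cdot]$ vanishes on the span of $z$ and $\rho z$. Put $u=\frac12(z-\rho z)$, so that $z=u+\rho u$, and consider
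\[I(R)=\int_G p^\lambda\,\tau_p\big(a\,e^{Ru}e^{Rg^*\rho u}\big)\,dg.\]
By~\eqref{EqWick} the integrand equals $p^\lambda\tau_p(1)\,a_p(Rl_g)\,e^{R^2\Phi(g)}$. Here $a_p\in SV$ is defined by $a=\wick{a_p}_p$, $l_g$ is the functional $B_p(\cdot,u+g^*\rho u)$, and
\[\Phi(g)=\tfrac12B_p(u,u)-\tfrac12\ovl{B_{gg^*}(u,u)}+\langle g(1+p)^{-1}u,u\rangle.\]

The function $\Phi$, the coefficients of $a_p$ and the functional $l_g\circ p^{-1/2}$ are bounded uniformly in $g$. Also $p^{1/2}(a_p)=e^{\chi(\xi)/2}a_p$. Hence $|a_p(Rl_g)|\le C(1+|R|)^de^{\chi(\xi)/2}$. So the integral converges and $I$ is entire. Averaging over left translations by $K$ replaces $e^{Rg^*\rho u}$ with a series that does not depend on $g$. Therefore the Taylor coefficients of $I$ have the form $T_\lambda(ac)$, $c\in\W$. Only the projection of $c$ to $\W_{-\chi}$ contributes, so $I=0$.

Now we compute the asymptotics of $I$. The squared distance in $V\oplus V$ from $(z,z)$ to the graph of $g$ is
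\[D(g)=\langle p(1+p)^{-1}z,z\rangle+\langle(1+gg^*)^{-1}z,z\rangle-2\Re\langle g(1+p)^{-1}z,z\rangle.\]
Using $p\rho=\rho p^{-1}$ we find that the first two terms equal $\langle u,u\rangle-2\Re B_p(u,u)$ and $\langle u,u\rangle+2\Re B_{gg^*}(u,u)$. The operator $g(1+p)^{-1}$ commutes with $\rho$, so the third term equals $-4\Re\langle g(1+p)^{-1}u,u\rangle$. Hence $\Re\Phi=\frac12\langle u,u\rangle-\frac14D$.

The action of $G$ on the open set of points with closed orbit and finite stabilizer is proper~\cite[Corollary 2.5]{MFK}. So $D$ is bounded away from zero outside any neighborhood of $1$. Near $1$ it is comparable to $|gz-z|^2$, so its minimum is nondegenerate. Also $d\Phi(1)=0$, because $[\eta u,u]=\langle\eta u,u\rangle=0$ for $\eta\in\g$. Since $l_1=\frac12[\cdot,z]$, Laplace's method gives
\[I(R)=R^{d-2m}e^{R^2\langle u,u\rangle/2}\big(C\bar a(z)+o(1)\big),\qquad R\to+\infty,\]
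with $C\ne0$. This contradicts $I=0$.
\end{proof}

\subsection{The positive forms}

\begin{thr}\label{ThrUnitary}
Let $w$ be a duality, $\lambda\in\z^*$ and $\lambda'=-w\ovl\lambda$. Suppose that $\chi=\lambda'-\lambda$ is a character of $G$ and $\nu=\frac12\Re(\lambda+\lambda')\in\Pi$. Then
\[(a,b)=T_\lambda(a\,\rho_w(b))\]
is a $\rho_w$-invariant positive semidefinite Hermitian form on $M_{\lambda,\lambda'}$. It is positive definite if $\lambda$ is real or if the reduction is stable. If $\lambda=\lambda'$ is real, the star-product defined by $T_\lambda$ is even and unitary.
\end{thr}
\begin{proof}
The assumptions give $\lambda=\nu-\chi/2+i\zeta$ with $\zeta$ real, $w\nu=-\nu$, $w\chi=\chi$ and $w\zeta=\zeta$. We fix $\nu$ and let $\zeta$ vary over all real $w$-invariant characters of $\g$.

Let $G'\subset G$ be the connected subgroup with Lie algebra $[\g,\g]\oplus\z^-$. It has the same roots as $G$, so $\nu$ lies in the polytope for $G'$. Let $\mc A'$ be the reduction of $\W$ by $G'$ with parameter $\nu$, and $T'$ be its sphere trace. Then $\mc A'$ is the quotient of $\mc M^w$ by the central elements $\hat\eta+\nu(\eta)$, $\eta\in\z^-$. The trace $T'$ vanishes on the summands of nonzero weight.

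Let $x=ac$ with $a\in\W_\chi$, $c\in\W_{-\chi}$. Up to a positive constant,
\[T_{\nu-\chi/2+i\zeta}(x)=\int_{\z^+\cap\mf p}e^{i\zeta(\eta)}F(\eta)\,d\eta,\qquad F(\eta)=e^{-\chi(\eta)/2}\int_{G'}p^\nu\tau_{pe^\eta}(x)\,dg.\]
The bound~\eqref{EqBound} remains true when $\eta$ has a small imaginary part. So $F$ is holomorphic and exponentially decaying in a tube. Hence its Fourier transform decays exponentially, and for a suitable Lebesgue measure $d\zeta$
\begin{equation}\label{EqFourier}
T'(x)=F(0)=\int T_{\nu-\chi/2+i\zeta}(x)\,d\zeta.
\end{equation}

The antiautomorphism $\sigma'=\sigma\gamma$ fixes $\z^-$, so it descends to $\mc A'$. It acts on $\gr\mc A'$ by $i^d$. On $\mc M_0$ we have $T_{\nu+i\zeta}\circ\sigma'=T_{\nu-i\zeta}$, so~\eqref{EqFourier} with $\chi=0$ shows that $\sigma'$ preserves $T'$. Note that $\sigma'^{-1}(a^\dagger)=\rho_w(a)$. Lemma~\ref{LemEven} for $G'$ now says that $\rho_w^2=s$ on $\mc A'$ and $T'(a\rho_w(a))\ge0$.

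The map $\rho_w$ sends $M_{\lambda,\lambda'}$ onto $M_{\lambda',\lambda}$. By Lemma~\ref{LemConvergence} the form is well defined, and for $c\in\mc A_\lambda$
\[(ca,b)=T_\lambda(a\rho_w(b)\rho_w^2(c))=(a,b\rho_w(c)).\]

Fix $a\in\mc M_\chi$ and put $h(\zeta)=T_{\nu-\chi/2+i\zeta}(a\rho_w(a))$. Multiplying $a$ on the left by an element of $S\z^+$ multiplies its image in the bimodule by $R(\zeta)$, where $R$ can be any polynomial. So~\eqref{EqFourier} gives $\int|R|^2h\,d\zeta\ge0$ for all polynomials $R$. Since $h$ decays exponentially, polynomials are dense in $L^2(|h|d\zeta)$. Since $h$ is continuous, we get $h\ge0$ everywhere. So the form is positive semidefinite, and in particular Hermitian.

A vector of zero norm lies in the kernel of the pairing between $M_{\lambda,\lambda'}$ and $M_{\lambda',\lambda}$. This kernel is zero by Theorem~\ref{ThrHR} if $\lambda$ is real, and by Proposition~\ref{PropKernel} if the reduction is stable. Finally, if $\lambda=\nu$, then $\sigma'$ descends to $\mc A_\nu$ and Lemma~\ref{LemEven} applies.
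\end{proof}

\section{Quiver varieties}\label{SecQuiver}
\subsection{Short star-products}

Fix a finite quiver with vertex set $I$; loops are allowed. Let $(\cdot,\cdot)$ be the symmetrized Euler form on $\ZN^I$. For a dimension vector $\bv$ let $V$ be the cotangent bundle of the space of representations, with its standard quaternionic structure, and let $G=\prod\GL(\bv_k)/\CN^*$. Then $\z^*=\{\lambda\in\CN^I:\lambda\cdot\bv=0\}$, where we discard the vertices with $\bv_k=0$. Let $X(\bv)$ be $\mu^{-1}(0)/\!/G$ with the reduced structure. Framed affine quiver varieties are the special case in which one extra vertex of dimension $1$ is added.

Let $\Sigma$ be the set of nonzero $\bv$ such that $(\bu,\bv-\bu)\le-2$ for all $0<\bu<\bv$. We use two results of Crawley-Boevey. First, for $\bv\in\Sigma$ the scheme $\mu^{-1}(0)$ is reduced and irreducible, and its general point is a simple representation~\cite[Theorems 1.2 and 5.6]{CB1}. So the reduction is stable. Second, for any $\bv$ the direct sum of representations gives an isomorphism $\prod S^{n_k}X(\bv^k)\to X(\bv)$ for certain $\bv^k\in\Sigma$~\cite[Theorem 1.1]{CB2}. This isomorphism is Poisson~\cite{BS} and respects the grading and $\rho$.

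For $\xi\in\mf p$ let $\bu(t)$ be the dimension vector of the sum of eigenspaces with eigenvalue greater than $t$. A pair of eigenvalues $x,y$ is separated by $t$ on an interval of length $|x-y|$. Hence
\[\Delta(\xi)=-\tfrac12\int(\bu(t),\bv-\bu(t))\,dt,\qquad\lambda(\xi)=\int\lambda\cdot\bu(t)\,dt.\]
So for $\bv\in\Sigma$ our standing assumption holds, and
\begin{equation}\label{EqPolytope}
\Pi=\{\lambda\text{ real}\ :\ |\lambda\cdot\bu|<-\tfrac12(\bu,\bv-\bu)\text{ for all }0<\bu<\bv\}.
\end{equation}

\begin{thr}\label{ThrQuiverBPR}
For every quiver and every dimension vector $\bv$, the algebra $\CN[X(\bv)]$ has an even unitary short star-product.
\end{thr}
\begin{proof}
For $\bv\in\Sigma$ this is Corollary~\ref{CorBPR}. In general, take the tensor product of $n_k$ copies of the star-product on $X(\bv^k)$, for all $k$. It is even, unitary and short, and it is preserved by permutations of equal factors. Restrict it to the invariants.
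\end{proof}

\subsection{Reflections}

Let $\bv\in\Sigma$. A vertex $j$ is {\it balanced} if it has no loops and $(\bv,e_j)=0$. It defines a reflection of $\z^*$ by $(r_j\lambda)_k=\lambda_k-(e_k,e_j)\lambda_j$. Isomorphisms between the corresponding quantizations are the well-known quantum reflection functors. We construct them in a way that keeps track of the trace.

\begin{lem}\label{LemReflection}
Let $j$ be balanced, and $z_j\in\z$ be the identity matrix at $j$. There is a filtered automorphism $\gamma_j$ of $\bigoplus_{\chi_j=0}\mc M_\chi$ that preserves the summands and acts on $\z$ by $r_j$. Moreover, $\gr\gamma_j$ is the identity modulo $z_j$, and $T_{r_j\lambda}\circ\gamma_j=T_\lambda$ for small real $\lambda$.
\end{lem}
\begin{proof}
Put $N=\bv_j$. We have $V=T^*\Hom(\CN^N,F)\oplus V_1$, where $F$ is the sum of the spaces at the other ends of the edges at $j$, so $\dim F=2N$. Write $\W=\W'\otimes\W''$ accordingly. We have $\g=\mf{gl}_N\oplus\g_1$, where $\g_1$ consists of the elements of $\bigoplus_{k\ne j}\mf{gl}(\bv_k)$ with zero trace on $F$. The reflection $r_j$ changes the sign of $\lambda|_{\mf{gl}_N}$ and preserves $\lambda|_{\g_1}$.

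Consider first the action of $\GL_N$ on $T^*\Hom(\CN^N,F)$. Here $\Delta(\xi)\ge\tr_{\CN^N}|\xi|$, so the previous sections apply. Let $\mc B=(\W'/\mf{sl}_N\W')^{\GL_N}$, let $\mc B_t$ be the reduction with parameter $t\cdot\tr$, and let $T'_t$ be its sphere trace. Put $U=U(\mf{sl}(F))$. By the first fundamental theorem of invariant theory, the map $U[z_j]\to\mc B$ is surjective on each filtered piece. By the same theorem for $\GL(F)$, the center of $U$ maps to $\CN[z_j]$.

The $\SL_N$-invariant polynomials of degree $kN$ on $\Hom(\CN^N,F)$ form a $\mc B_t$-module with $t=\pm(k+N)$. As a $U$-module it is irreducible with highest weight $k\varpi_N$. So for all $t$ the central character of $\mc B_t$ is $(\varrho+\frac t2,\varrho-\frac t2)$, where $\varrho$ is the half-sum of positive roots of $\mf{gl}_N$. It is unchanged by $t\mapsto-t$, and so is $T'_t(1)$. The functional $T'_t$ is an ordinary trace on $U$, and $U$ is the sum of its center and $[U,U]$. Hence $T'_t=T'_{-t}$ on $U$.

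For small real $t$, Theorem~\ref{ThrHR} identifies the kernel of $U\to\mc B_t$ with the kernel of the pairing $T'_t(xy)$. So it is the same for $t$ and $-t$. By Corollary~\ref{CorStar}, $\mc B$ is free over $\CN[z_j]$, so it embeds in the product of these $\mc B_t$. Therefore the automorphism $z_j\mapsto-z_j$ of $U[z_j]$ descends to $\mc B$. Its extension to $\mc B\otimes\W''$ fixes $\g_1$ pointwise. Reducing by $[\g_1,\g_1]$ we get $\gamma_j$.

It remains to compare the traces. For positive $q\in\SL(F)$ and $x\in U$ put
\[\Psi_t(q,x)=\int_{\GL_N}(\det p)^t\,\tau_{pq}(x)\,dg.\]
For Hermitian $\eta\in\mf{sl}(F)$ the function $r\mapsto\Psi_t(e^{r\eta},x)$ is holomorphic near $\RN$. By Lemma~\ref{LemTau} its derivatives at $0$ are $T'_t(\eta^kx)$. Hence $\Psi_t=\Psi_{-t}$. Let $G_1$ be the connected group with Lie algebra $\g_1$. For $y\in\W''$, Fubini's theorem gives
\[T_\lambda(z_j^kx\otimes y)=(-N\lambda_j)^k\int_{G_1}q^\lambda\,\Psi_{\lambda_j}(q,x)\,\tau_q(y)\,dg_1,\qquad q=g_1^*g_1.\]
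Replacing $\lambda$ with $r_j\lambda$ multiplies this by $(-1)^k$, and so does applying $\gamma_j$.
\end{proof}

Let $J$ be a set of balanced vertices, possibly empty, that spans a disjoint union of Dynkin diagrams of types $A_1$, $D_{2k}$, $E_7$, $E_8$. Let $w_J$ be the longest element of the corresponding Weyl group. For these types $(w_J\lambda)_j=-\lambda_j$ for all $j\in J$. Every involution in the Coxeter group attached to the balanced vertices is conjugate to some $w_J$~\cite{R}.

\begin{thr}\label{ThrQuiver}
Let $\bv\in\Sigma$, $\lambda\in\z^*$ and $\lambda'=-w_J\ovl\lambda$. Suppose that $\lambda'-\lambda\in\ZN^I$ and
\[|\Re(\lambda+\lambda')\cdot\bu|<-(\bu,\bv-\bu)\qquad\text{for all }0<\bu<\bv.\]
Then $M_{\lambda,\lambda'}$ is a nonzero unitarizable Harish-Chandra bimodule.
\end{thr}
\begin{proof}
The fixed characters of $w_J$ are those with $\chi_j=0$ for $j\in J$, and $\z^-$ is spanned by the $z_j$, $j\in J$. Write $w_J$ as a product of reflections $r_j$. By Lemma~\ref{LemReflection} the corresponding product of the $\gamma_j$ makes $w_J$ a duality. The reduction is stable, so~\eqref{EqPolytope} and Theorem~\ref{ThrUnitary} give unitarizability. The bimodule is nonzero by Corollary~\ref{CorStar}(1), since any character of $G$ extends from a closed free orbit to a semi-invariant function.
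\end{proof}

\subsection{Kleinian singularities, connection with unitary representations of $\SL(2,\CN)$}

Let the quiver be an affine Dynkin diagram of type $A$, $D$ or $E$, and $\bv=\delta$ be the minimal imaginary root. Then $\delta\in\Sigma$, $X$ is the Kleinian singularity, and $\mc A_\lambda$ are its filtered quantizations~\cite{H}. All vertices are balanced, and the reflections generate the finite Weyl group $W$. The inequalities~\eqref{EqPolytope} become $|\lambda\cdot\bu|<\frac12(\bu,\bu)$. The Voronoi cell of a root lattice is cut out by the roots~\cite[Chapter 21]{CS}, so $\Pi$ is its interior:
\[|\lambda\cdot\alpha|<1\qquad\text{for all roots }\alpha.\]

\begin{cor}
Let $X$ be any Kleinian singularity. Suppose that $-\ovl\lambda\in W\lambda$ and $|\Re\lambda\cdot\alpha|<1$ for all roots $\alpha$. Then $\mc A_\lambda$ has a positive trace. If $\lambda$ is real, the corresponding short star-product is even and unitary.
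\end{cor}
\begin{proof}
Let $W'$ be the stabilizer of $\operatorname{Im}\lambda$. It is a reflection group and $-\Re\lambda\in W'\Re\lambda$. Choose a chamber for $W'$ whose closure contains $\Re\lambda$. Then the longest element of $W'$ is an involution that sends $\lambda$ to $-\ovl\lambda$. By Lemma~\ref{LemReflection} we can conjugate $\lambda$ by $W$, so we can assume that this involution is $w_J$. Now apply Theorems~\ref{ThrQuiver} and~\ref{ThrUnitary}.
\end{proof}

In type $A$ the algebras $\mc A_\lambda$ are generalized Weyl algebras. In the notation of~\cite{K1}, the numbers $\lambda\cdot\alpha$ are the differences $c_k-c_l$, and $w_J$ is the involution of the indices such that $c_k+\ovl{c'_{w_J(k)}}=1$. The condition of Theorem~\ref{ThrQuiver} becomes $0<\Re c_k+\Re c'_k<2$ for all $k$. In the terminology of~\cite{K1}, it says that all indices are good.

In type $A_1$ the algebra $\mc A_\lambda$ is a central reduction of $U(\mf{sl}_2)$. For $J=\emptyset$ we get the parameters with $2\Re\lambda\cdot\alpha\in\ZN$, which give the unitary principal series of $\SL(2,\CN)$. For nonempty $J$ we get the real parameters with $|\lambda\cdot\alpha|<1$, which give the whole complementary series. So in this case the bound in Theorem~\ref{ThrQuiver} is sharp.

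\end{document}
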